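\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\CCa}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rat}{Rat}

\begin{document}
\title{A double limit theorem for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

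\begin{abstract}
When does a sequence in a hyperbolic component of rational maps have a limit in moduli space? Such a sequence pinches a lamination in the Fatou set. We show that a subsequence converges if the pinching can be done topologically, by collapsing suitably small sets that do not separate the sphere, with an expanding result. The criterion applies to every hyperbolic component with connected Julia set, and it allows the limiting critical orbits to be infinite and recurrent. For matings of Blaschke products it gives an analogue of William Thurston's double limit theorem, with an explicit hypothesis that holds for almost every pair of degenerations whose limits have degree at least two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a topological criterion for a sequence of hyperbolic rational maps to have a limit. It is a counterpart of W.~Thurston's double limit theorem for Kleinian groups \cite{Thu98}.

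Throughout, $f$ is a hyperbolic rational map of degree $d\ge2$ with connected Julia set~$J$. Then $J$ is locally connected and has zero area, and the Fatou components are disks, only finitely many of which exceed any given diameter (see \cite[Section~19]{Mil06}). Each Fatou component $U$ has a circle $\TT_U$ of prime ends, and each prime end lands at a point of~$J$.

\begin{definition}
A \emph{deformation} of $f$ is a hyperbolic rational map $g$, together with an orientation-preserving homeomorphism $h$ of $\CCa$ that takes $J$ to the Julia set of $g$ and conjugates $f$ to $g$ near~$J$.
\end{definition}

Every map in the hyperbolic component of $f$ occurs as a deformation \cite{MSS83,McM88}.

\begin{question}\label{q:main}
When is a sequence of deformations $(f_j,h_j)$ bounded in the moduli space $\mathcal M_d=\Rat_d/\mathrm{PSL}_2(\mathbb C)$?
\end{question}

This is a realization problem: the sequence suggests a topological dynamical system, and we want a rational map to go with it. For finite critical orbits, realization is governed by W.~Thurston's obstructions \cite{DH93}. D.~Thurston \cite{Thu20} found a positive criterion for maps of hyperbolic type, in which one exhibits an object certifying that the rational map exists, and he asked for extensions to infinite post-critical sets. We give a positive criterion for Question~\ref{q:main}, with no finiteness assumption on the limit.

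The input is the degeneration inside the individual Fatou components. For disjoint intervals $I,I'\subset\TT_U$, let $w_j(I,I')$ be the modulus of the family of paths in $h_j(U)$ that join $h_j(I)$ to $h_j(I')$.

\begin{definition}
A pair of distinct prime ends $s,t\in\TT_U$ is a \emph{leaf} of the sequence if $\sup_j w_j(I,I')=\infty$ for all disjoint open intervals $I\ni s$ and $I'\ni t$. We draw a leaf as the hyperbolic geodesic in $U$ from $s$ to~$t$.
\end{definition}

Since $w_j$ is a function of a cross-ratio, the leaves can be read off from the Blaschke products that model $f_j$ on its Fatou components. One does not need to know how these components sit in the sphere.

Call a Fatou component \emph{isolated} if it is a Jordan domain whose closure meets the closure of no other Fatou component. In this paper a continuum has more than one point.

\begin{definition}\label{def:bind}
Let $\sim$ be a closed equivalence relation on $J$ that identifies the two landing points of every leaf, and suppose $f$ descends to a map $F$ of the compact metrizable space $Q=J/{\sim}$. For a class $x\in Q$, let $\widehat x\subset\CCa$ be the union of $x$ and the leaves that land in it. We say that $\sim$ \emph{binds} the sequence if the following hold.
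\begin{enumerate}
\item[(B1)] For each class $x$, the set $J\setminus x$ lies in one component of $\CCa\setminus\widehat x$.
\item[(B2)] There is an $\eps>0$ so that every continuum in $Q$ has a forward image of diameter greater than~$\eps$.
\item[(B3)] Each class is either totally disconnected or the boundary of an isolated Fatou component.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $(f_j,h_j)$ be a sequence of deformations of a hyperbolic rational map with connected Julia set. If some equivalence relation binds the sequence, then the sequence is bounded in $\mathcal M_d$. Furthermore, for each limit point $g$ there is a continuous surjection $\chi\colon J(g)\to Q$ with $\chi\circ g=F\circ\chi$.
\end{theorem}

The hypotheses are topological. No eigenvalue or energy has to be estimated, the Fatou components may touch, and the critical points of $F$ may be recurrent. Proposition~\ref{prop:test} gives a simple test for~(B2).

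The basic example is the hyperbolic component of $z^d$, which corresponds to quasi-Fuchsian space. All our Blaschke products will fix $0$ and~$1$. Given two of them, $B^+$ and $B^-$, of degree $d$, glue $B^+$ acting inside the unit circle to $B^-$ acting outside it, using the orientation-preserving conjugacy on the circle that fixes~$1$. The result is a deformation of $z^d$, their \emph{mating} \cite{McM88}.

Let $B$ be a Blaschke product of degree $e$, with $2\le e\le d$, and let $H\subset\partial\DD$ consist of $d-e$ points, the \emph{holes}. For Blaschke products $B_j$ of degree $d$, write $B_j\to(B,H)$ if the zeros of $B_j$ converge to the zeros of $B$ together with the points of~$H$. Call $(B,H)$ \emph{generic} if the forward $B$-orbits of the holes are infinite and pairwise disjoint, and each accumulates on a periodic point. The \emph{angle} of a hole $\zeta$ is
\begin{equation}\label{eq:angle}
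\theta(\zeta)\coloneqq\sum_{n\ge0}\frac{\#\bigl(B^{-n}(H)\cap[1,\zeta)\bigr)}{d^{\,n+1}},
\end{equation}
where $[1,\zeta)$ is the counterclockwise arc.

\begin{theorem}[Double limit theorem]\label{thm:double}
Suppose $B_j^+\to(B^+,H^+)$ and $B_j^-\to(B^-,H^-)$, where both limits are generic. If no hole in $H^+$ has the same angle as a hole in $H^-$, then the matings of $B_j^+$ and $B_j^-$ are bounded in $\mathcal M_d$. For any $B^+$ and $B^-$, these hypotheses hold for Lebesgue almost every $(H^+,H^-)$.
\end{theorem}

There is no restriction on the rates or directions of approach. The condition on angles cannot be dropped: if $B_j^+=B_j^-$ and there is a hole, then the mating is $B_j^+$ itself, and one of its fixed-point multipliers tends to infinity.

At the other extreme, when all Fatou components are isolated, one relation binds every sequence. So, as for Kleinian groups, the double limit theorem comes with an analogue of the compactness theorem for acylindrical manifolds \cite{Thu86}. This analogue was asked for by McMullen \cite[Question~5.3]{McM95}.

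\begin{corollary}\label{cor:carpet}
If $J$ is a Sierpi\'nski carpet, the hyperbolic component of $f$ is bounded.
\end{corollary}

Theorem~\ref{thm:main} rests on an a priori bound. Consider the paths in the sphere of $f_j$ that travel a definite distance as measured in $Q$, and let $W_j$ be roughly the modulus of this family. We suppose $W_j\to\infty$ and reach a contradiction using three ingredients.

The first ingredient is a loosening inequality (Section~\ref{sec:windows}). Condition~(B1) provides simply connected neighborhoods of the classes. By (B2) and the series law, pulling back by an iterate shortens hyperbolic distances of order $W_j$ in these neighborhoods, unless critical values intervene.

The second ingredient, which is the main one, is the Schwarz lemma (Section~\ref{sec:iter}). Hyperbolic disks around the attracting cycles form a continuous family of forward-invariant sets. We stop this family at a size where no critical value intervenes, and there invariance contradicts loosening. It follows that, locally, each Fatou component has size $o(W_j)$. Only one fixed iterate is used, so recurrence of critical points plays no role.

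The third ingredient is that $J$ has zero area (Section~\ref{sec:proof}). By the previous step, most of a wide family of paths avoids all the large Fatou components. A covering argument shows that such paths account for only a small fraction of~$W_j$.

Section~\ref{sec:traces} sets up the notation, and Section~\ref{sec:matings} deduces Theorem~\ref{thm:double}.

\subsection{Prior work}

The closest predecessor is Luo's work \cite{Luo22}, which proves versions of both compactness theorems for \emph{quasi post-critically finite} sequences. Convergence of pinching deformations was proved by Ha\"issinsky--Tan \cite{HT04} and Cui--Tan \cite{CT18}. These results have geometrically finite limits. In Theorem~\ref{thm:double}, by contrast, every leaf has an infinite orbit. Criteria for divergence are due to Makienko \cite{Mak00} and Tan \cite{Tan02}.

Epstein \cite{Eps00} and Nie--Pilgrim \cite{NP19} found bounded components of quadratic and bicritical maps. Dudko and Luo \cite{DL25} proved Corollary~\ref{cor:carpet} for components with $2d-2$ attracting cycles. They also report that in lectures in 2022 Kahn presented an approach to all carpet components, by estimating the degeneration around small Julia sets. Our treatment of isolated components may overlap with that approach, and we claim no priority for the corollary. Our concern is with Fatou components that touch.

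Assuming that a modulus is huge, and then using the series law with bounded additive errors, is Kahn's method from renormalization theory \cite{Kah06}. Its relation to the loosening of elastic graphs is explained in \cite[Section~1.1]{Thu20}. The use of the measure of maximal entropy to detect divergence comes from DeMarco \cite{DeM05,DeM07}.

\subsection{Future directions}

Theorem~\ref{thm:main} gives a sufficient condition only. Its main limitation concerns rotation. If a multiplier tends to an irrational rotation, one expects the leaves to bound an invariant circle, which (B2) forces us to collapse. For this reason Theorem~\ref{thm:double} leaves out limits of degree one.

\begin{question}
Does Theorem~\ref{thm:double} extend to the case where $B^+$ or $B^-$ is an irrational rotation?
\end{question}

We also do not prove that $\chi$ is injective when $\sim$ is generated by the leaves, or that a common angle in Theorem~\ref{thm:double} always forces divergence.

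\section{Traces of paths}\label{sec:traces}

Until the end of Section~\ref{sec:proof}, fix a sequence $(f_j,h_j)$ and a relation that binds it. The relation also binds every subsequence. The letter $C$ denotes constants independent of~$j$.

Let $J_j=h_j(J)$ and let $q\colon J\to Q$ be the projection. By (B3), $Q$ has more than one point. Fix a metric $\sigma$ on $Q$, and use the same letter for its pull-back to~$J$. Set
\[
\Sigma(x,r)\coloneqq\{\,y\in J\mid\sigma(x,y)\le r\,\}.
\]

Let $\mathcal P$ be the union of the finitely many Fatou components that meet the post-critical set of~$f$. We may assume that
\begin{equation}\label{eq:conj}
h_j\circ f^n=f_j^n\circ h_j\quad\text{outside }f^{-n}(\mathcal P).
\end{equation}
Indeed, if $f(U)\not\subset\mathcal P$, then $f$ is univalent on $U$ and $f_j$ is univalent on $h_j(U)$. Redefine $h_j$ on $U$ as $f_j^{-1}\circ h_j\circ f$, by induction on the time $U$ takes to reach~$\mathcal P$. This changes nothing near $\partial U$. Since the diameters of the components tend to zero, $h_j$ is still a homeomorphism.

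The \emph{modulus} $\Mod\Gamma$ of a path family is the infimum of the areas of the \emph{admissible} conformal metrics, those in which every path has length at least~$1$. Modulus is subadditive, and passing to subpaths can only increase it. For a rational map $g$, pulling back metrics gives
\begin{equation}\label{eq:push}
\Mod\Gamma\le\deg(g)\cdot\Mod g(\Gamma).
\end{equation}

\begin{definition}
A sequence of path families is \emph{narrow} if their moduli are bounded. The \emph{trace} of a set $X$ in the sphere of $f_j$ is $q(h_j^{-1}(X)\cap J)\subset Q$. An empty trace has diameter~$0$. Let $\Gamma_j(\eta)$ be the family of paths whose trace has diameter at least~$\eta$.
\end{definition}

The trace of $f_j(X)$ is the image under $F$ of the trace of~$X$. For each $j$ and $\eta>0$ the modulus of $\Gamma_j(\eta)$ is finite, as its paths have spherical length bounded below.

For a closed interval $I\subset\TT_U$, let $P_j(I)\subset h_j(U)$ be the hyperbolic half-plane on which the harmonic measure of $h_j(I)$ is at least~$1/2$. A path in $h_j(U)$ \emph{reaches} a set $T\subset\TT_U$ if it lands at a prime end in $h_j(T)$, or meets $P_j(I)$ for some interval $I\subset T$.

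\begin{lemma}\label{lem:noleaf}
If $T,T'\subset\TT_U$ are disjoint compact sets that are not joined by a leaf, then the paths in $h_j(U)$ that reach both form a narrow family.
\end{lemma}

\begin{proof}
The leaves form a closed subset of the pairs of distinct prime ends. So $T$ and $T'$ have closed neighborhoods, each a finite union of intervals, that are disjoint and not joined by a leaf. Each path in question meets $P_j(I)$ and $P_j(I')$ for some components $I$ and $I'$ of these neighborhoods. By compactness of $I\times I'$ and subadditivity, $w_j(I,I')$ is bounded. Hence the hyperbolic distance between $P_j(I)$ and $P_j(I')$ is bounded below. The modulus of the paths joining two half-planes is a finite decreasing function of their distance.
\end{proof}

A \emph{$\delta$-jump} of a path is a subpath with endpoints in $J_j$ and interior in the Fatou set, whose trace has diameter at least~$\delta$. If a path has no $\delta$-jump, then its trace is \emph{$\delta$-connected}: any two of its points are joined by a finite chain in it with steps less than~$\delta$.

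\begin{lemma}\label{lem:jump}
For each $\delta>0$, the paths with a $\delta$-jump form a narrow family.
\end{lemma}

\begin{proof}
Only finitely many Fatou components have a boundary of $\sigma$-diameter at least~$\delta$. Cover their circles of prime ends by finitely many closed intervals of $\sigma$-diameter less than $\delta/3$. A $\delta$-jump joins two intervals at positive $\sigma$-distance, and Lemma~\ref{lem:noleaf} applies to these.
\end{proof}

\begin{lemma}\label{lem:expand}
There is an $\eps_0>0$, with $\diam Q>2\eps_0$, that has the following property. For each $\eta>0$ and each sufficiently large $N$, say $N\ge N(\eta)$, there is a $\delta\in(0,\eta)$ so that if $\gamma\in\Gamma_j(\eta)$ has no $\delta$-jump, then the trace of $f_j^N(\gamma)$ has diameter greater than~$2\eps_0$.
\end{lemma}

\begin{proof}
Take $\eps$ from (B2). The map $F$ sends no continuum to a point, since a small subcontinuum would violate (B2). So every continuum $X$ has $\diam F^n(X)>\eps$ for some $n\ge1$. The continua of diameter at least $\eta$ form a compact set in the Hausdorff topology, so for these we can bound $n$ by some $N(\eta)$. By compactness again, there is an $\eps_0>0$ with $\diam F^k(X)\ge3\eps_0$ whenever $\diam X\ge\eps$ and $0\le k\le N(\eps)$. It follows that $\diam F^N(X)\ge3\eps_0$ whenever $\diam X\ge\eta$ and $N\ge N(\eta)$. Finally, a Hausdorff limit of $\delta$-connected sets with $\delta\to0$ is connected, which gives~$\delta$.
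\end{proof}

The quantity we want to bound is
\[
W_j\coloneqq1+\Mod\Gamma_j(\eps_0).
\]
Lemmas~\ref{lem:jump} and~\ref{lem:expand} and inequality~\eqref{eq:push} show that, for each $\eta>0$,
\begin{equation}\label{eq:compare}
\Mod\Gamma_j(\eta)\le C(\eta)\,W_j.
\end{equation}

The next lemma is the only place where we use (B1).

\begin{lemma}\label{lem:barrier}
Let $x\in Q$, and let $Y\subset J\setminus x$ be compact and non-empty. There are an $\eta>0$ and continua $A_j\supset h_j(Y)$ with the following property. Let $S_j$ be either $h_j(\Sigma(x,\eta))$, or $P_j(I)$ for a fixed interval $I$ landing in $\Sigma(x,\eta)$. Then $\overline{S_j}$ is disjoint from $A_j$, and the paths from $S_j$ to $A_j$ that are not in $\Gamma_j(4\eta)$ form a narrow family.
\end{lemma}

\begin{proof}
A \emph{chord} is the closure of a complete geodesic in a Fatou component. Say that two points of $J\setminus x$ are related if they are joined by a finite chain of continua in $J\setminus x$ and chords disjoint from~$\widehat x$. Since $J$ is locally connected, nearby points are related. The set $\widehat x$ is closed, so by (B1) any two points of $J\setminus x$ are joined by a path avoiding it. The two ends of an excursion of this path into a Fatou component are not separated by a leaf of $\widehat x$, so they are related too. Hence all points of $J\setminus x$ are related.

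Cover $Y$ by finitely many continua in $J\setminus x$ and join these by chains. We get a continuum $A$, disjoint from $\widehat x$, consisting of a compact subset of $J$ and finitely many chords. Let $A_j$ be $h_j(A)$ with the image of each chord straightened to a geodesic.

For small $\eta$, the set $\Sigma(x,6\eta)$ and all the leaves landing in it are disjoint from~$A$. Otherwise a limit of such leaves would be a leaf of $\widehat x$ crossing a chord. In particular, $I$ contains no end of a chord of $A$, so $\overline{S_j}$ misses~$A_j$.

A chord of $A$ cuts its circle of prime ends into closed intervals $I_1$ and $I_2$, and its straightening bounds both $P_j(I_1)$ and $P_j(I_2)$. Let $T_i$ be the set of prime ends in $I_i$ that land in $\Sigma(x,6\eta)$. Apply Lemma~\ref{lem:noleaf} to $(T_1,I_2)$ and $(T_2,I_1)$ for each chord. If $S_j=P_j(I)$, apply it also to $I$ and the set of prime ends at $\sigma$-distance at least $2\eta$ from~$x$. Outside a narrow family, a path from $S_j$ to $A_j$ therefore meets $J_j$, first at $\sigma$-distance less than $2\eta$ from $x$, and last at $\sigma$-distance more than $6\eta$ from~$x$.
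\end{proof}

\section{Loosening in windows}\label{sec:windows}

For a hyperbolic domain $V$, write $\dist_V$ and $\diam_V$ for distance and diameter in the metric of curvature~$-1$.

\begin{definition}
A \emph{window} with \emph{margin} $\eta>0$ is a sequence of pairs $S_j\subset V_j$, with $V_j\subset\CCa$ a simply connected hyperbolic domain, so that
\begin{enumerate}
\item[(W1)] the trace of $V_j$ has diameter at most $2\eps_0$, and
\item[(W2)] the paths from $S_j$ to $\partial V_j$ that are not in $\Gamma_j(4\eta)$ form a narrow family.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:windows}
Let $s$ be a prime end landing in the class $x$, and let $Y\subset J\setminus x$ be compact. There is a window $(P_j(I),V_j)$ with $s$ in the interior of $I$, with $\overline{P_j(I)}\subset V_j$, and with $V_j$ disjoint from $h_j(Y)$.
\end{lemma}

\begin{proof}
Add to $Y$ all points at $\sigma$-distance at least $\eps_0$ from $x$, and apply Lemma~\ref{lem:barrier}. For a short interval $I$ around $s$, let $V_j$ be the component of $\CCa\setminus A_j$ containing $P_j(I)$.
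\end{proof}

\begin{proposition}\label{prop:loosen}
Let $(S_j,V_j)$ be a window with margin $\eta$, let $N\ge N(\eta)$, and let $V_j'$ be simply connected hyperbolic domains satisfying \textup{(W1)}. There is a constant $C$ with the following property. Let $\beta$ be a path in $S_j$ from $w$ to $z$, and let $\Delta_r\subset\Delta_R$ be concentric closed hyperbolic disks in $V_j'$ of radii $r\le R$. Suppose that
\[
f_j^N(\beta)\subset\Delta_R,\qquad f_j^N(w)\in\Delta_r,
\]
and that $f_j^N$ has no critical value in $\Delta_R\setminus\Delta_r$. Then, for all $s\in[0,1]$,
\[
\dist_{V_j}(w,z)\le(1-s)R+C\,(s^2W_j+r+1).
\]
\end{proposition}

\begin{proof}
Write $g=f_j^N$, and let $\Omega$ be the component of $g^{-1}(V_j')$ containing~$\beta$. A \emph{crosscut} of $\Omega$ is a properly embedded open arc. Let $\Gamma'$ be the family of crosscuts that avoid $w$ and $z$ and have odd intersection number with~$\beta$. We first show that
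\begin{equation}\label{eq:upper}
\Mod\Gamma'\le R/\pi+C(r+1).
\end{equation}

Let $T$ be the tree formed by the geodesic segments from the center of $\Delta_R$ to $g(w)$, to $g(z)$, and to the critical values in~$\Delta_r$. A slightly larger disk than $\Delta_R$ contains no further critical values, and $g$ is a covering over the complement of $T$ in it. So the deformation retraction of this disk onto $T$ lifts, and $\beta$ is homotopic in $\Omega$, relative to its endpoints, to a path $\beta^*$ without backtracking in the finite graph $g^{-1}(T)$. Let $\alpha=T\setminus\Delta_r$, which is empty or a segment ending at~$g(z)$. Each lift of $\alpha$ is a dead end of the graph, so $\beta^*$ can use only the lift $\widetilde\alpha$ that ends at~$z$. Every crosscut in $\Gamma'$ meets $\beta^*$, and hence meets
\[
g^{-1}(T\cap\Delta_r)\cup\widetilde\alpha.
\]

Given a geodesic segment $\tau\subset V_j'$ of length $L$, identify $V_j'$ conformally with $\RR\times(0,\pi)$ so that $\tau=[0,L]\times\{\pi/2\}$. The \emph{box} of $\tau$ is $(-\pi/2,L+\pi/2)\times(0,\pi)$. The metric equal to $1/\pi$ times the Euclidean metric on the box has area $L/\pi+1$, and a path from $\tau$ to the boundary of the box has length at least~$1/2$. Pull this metric back by~$g$. We see that the crosscuts of $\Omega$ meeting $g^{-1}(\tau)$ have modulus at most $d^N(L/\pi+1)$. If the box contains no critical value, we can use a single inverse branch, so the crosscuts meeting one given lift of $\tau$ have modulus at most $L/\pi+1$.

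In the strip coordinates for $\alpha$, delete from $\alpha$ the points whose horizontal coordinate is within $\pi$ of that of a critical value in~$V_j'$. Use the first estimate on the deleted segments and on the segments of $T\cap\Delta_r$. Use the second on the remaining segments of~$\alpha$. The number of segments is bounded in terms of $d^N$, so this proves~\eqref{eq:upper}.

Now let $\ell=\dist_{V_j}(w,z)$, and identify $V_j$ with $\RR\times(0,\pi)$ so that $w=(0,\pi/2)$ and $z=(\ell,\pi/2)$. The vertical segments separating $w$ from $z$ have modulus $\ell/\pi$, and almost all of them land on $\partial V_j$ at both ends. Take $\delta$ from Lemma~\ref{lem:expand}. Discard the verticals that fail to land, have a $\delta$-jump, or contain one of the exceptional paths in~(W2). The remaining family $\Gamma$ has modulus at least $\ell/\pi-C$.

Take $\gamma\in\Gamma$ and follow it, in either direction, from a point of $\gamma\cap\beta$ to $\partial V_j$. The trace of this subpath has diameter at least~$4\eta$. Cut it at the first moment when the trace so far has diameter at least~$\eta$. This happens at a point of $J_j$, and the diameter is then at most $\eta+\delta$. So both parts lie in $\Gamma_j(\eta)$. By Lemma~\ref{lem:expand} and (W1), the first part is not contained in~$\Omega$.

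Thus each of the finitely many components of $\gamma\cap\Omega$ that meet $\beta$ is a crosscut of $\Omega$, and is disjoint from some subpath of $\gamma$ in $\Gamma_j(\eta)$. Since $\gamma$ separates $w$ from $z$, one of these crosscuts belongs to~$\Gamma'$. So if $\rho'$ is admissible for $\Gamma'$ and $\rho''$ is admissible for $\Gamma_j(\eta)$, then $\max\bigl((1-s)\rho',s\rho''\bigr)$ is admissible for~$\Gamma$. Therefore
\[
\ell/\pi-C\le(1-s)^2\Mod\Gamma'+s^2\Mod\Gamma_j(\eta).
\]
Now use \eqref{eq:upper} and~\eqref{eq:compare}.
\end{proof}

\section{Iteration inside Fatou components}\label{sec:iter}

In this section we assume that $W_j\to\infty$.

\begin{proposition}\label{prop:small}
Every window of the form $(P_j(I),V_j)$ satisfies $\diam_{V_j}P_j(I)=o(W_j)$.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the finite forward orbit of the Fatou component in question. By Lemma~\ref{lem:windows}, we can include the given window in a finite list $(P_j(I_k),V_{j,k})$ so that the interiors of the $I_k$ cover the circles $\TT_U$ for $U\in\mathcal U$. Let $\eta$ be the least margin, and let $N=N(\eta)$. Cut each $I_k$ into finitely many closed \emph{short intervals}, each of which $f^N$ maps into some~$I_l$. These choices do not depend on~$j$.

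We drop $j$ from the notation for sets and points. Write $\dist$ for hyperbolic distance in a Fatou component of $f_j$, and $\dist_k$ for distance in~$V_k$. We need three facts.
\begin{enumerate}
\item[(a)] On $P(I_k)$ we have $\dist_k\le C\dist$.
\item[(b)] There is a constant $u$ so that each point of $P(I_k)$ is within distance $u$ of $P(I')$ for some short interval $I'\subset I_k$.
\item[(c)] If $f^N(I')\subset I_l$, then $f_j^N(P(I'))\subset P(I_l)$.
\end{enumerate}
For (a), note that the complement of $V_k$ is connected, and meets $J_j$ by (W1). If it comes within distance $\eps$ of a point of $P(I_k)$, then every circle around that point with radius between $\eps$ and $1$ meets both $P(I_k)$ and~$\partial V_k$. These circles have empty trace, so (W2) bounds $\eps$ from below. Thus $V_k$ contains a definite neighborhood of the convex set $P(I_k)$, and (a) follows from the Schwarz lemma. Fact~(b) holds because some short interval has definite harmonic measure from the given point. Fact~(c) holds because proper maps push harmonic measure forward to harmonic measure.

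Choose points $a_U\in h_j(U)$, for $U\in\mathcal U$, with $f_j(a_U)=a_{f(U)}$, by taking the attracting cycle and suitable preimages. Let $E_t$ be the union of the closed hyperbolic disks of radius $t$ around these points. By the Schwarz lemma,
\begin{equation}\label{eq:invariant}
f_j(E_t)\subset E_t.
\end{equation}
For an interval $I'\subset\TT_U$, let $b(I')$ be the point of $P(I')$ nearest to $a_U$, and let $t(I')$ be its distance from~$a_U$. Put $b_k=b(I_k)$ and
\[
\varphi(t)\coloneqq\max_k\,\max_{z\in P(I_k)\cap E_t}\dist_k(b_k,z),
\]
where an empty maximum is~$0$. The convex set $P(I_k)\cap E_t$ first appears as the single point $b_k$ and then grows continuously. So $\varphi$ is continuous and non-decreasing, and $\varphi(0)=0$. For $z\in P(I_k)$, the hyperbolic law of cosines gives
\[
\dist(a_U,z)\ge\dist(a_U,b_k)+\dist(b_k,z)-2.
\]
So if we move a point of $P(I_k)\cap E_t$ a distance $u+2$ towards $b_k$, we reach either $b_k$ or~$E_{t-u}$. By (a),
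\begin{equation}\label{eq:slow}
\varphi(t-u)\ge\varphi(t)-C.
\end{equation}

Call the following numbers \emph{special}:
\begin{itemize}
\item $\varphi(t(I'))$, for each short interval $I'$, and
\item $\dist_l(b_l,v)$, for each $l$ and each critical value $v$ of $f_j^N$ in~$V_l$.
\end{itemize}
There are boundedly many of them. If the proposition fails, then $\sup\varphi>\tau_0W_j$ along a subsequence, for some $\tau_0>0$. Pass to a further subsequence so that the special numbers, divided by $W_j$, converge in $[0,\infty]$. Choose $\tau\in(0,\tau_0)$ smaller than all the non-zero limits. Set $R=\tau W_j$, and let $r$ be the largest special number that is at most $R$ (or $0$ if there is none). Then $r=o(W_j)$. By continuity, there is a $t$ with $\varphi(t)=R$.

By \eqref{eq:slow}, (a), and (b), for large $j$ there are a short interval $I'\subset I_k$ and a point $z\in P(I')\cap E_t$ with $\dist_k(b_k,z)\ge R-C$. Let $w=b(I')$. Since $t(I')\le t$, the special number $\varphi(t(I'))$ is at most $R$, and hence at most~$r$. So $\dist_k(b_k,w)\le r$, and
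\[
\dist_k(w,z)\ge R-r-C.
\]

Let $\beta$ be the geodesic from $w$ to $z$ in their Fatou component. It lies in $P(I')\cap E_t$. Choose $l$ with $f^N(I')\subset I_l$, and center $\Delta_r$ and $\Delta_R$ at $b_l\in V_l$. By (c) and~\eqref{eq:invariant},
\[
f_j^N(\beta)\subset P(I_l)\cap E_t\subset\Delta_R,
\qquad
f_j^N(w)\in P(I_l)\cap E_{t(I')}\subset\Delta_r.
\]
By the choice of $r$, there is no critical value in $\Delta_R\setminus\Delta_r$. Proposition~\ref{prop:loosen} now gives
\[
R-r-C\le(1-s)R+C(s^2W_j+r+1).
\]
Divide by $W_j$ and let $j\to\infty$. We find $s\tau\le Cs^2$ for every $s\in[0,1]$, which is false for small positive~$s$.
\end{proof}

Call a Fatou component \emph{collapsed} if its boundary lies in one class. By (B3) it is then isolated, and its boundary is the whole class. Images of collapsed components are collapsed. So are preimages, since $F$ sends no continuum to a point. For these components we also need to control a neighborhood.

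\begin{proposition}\label{prop:collapsed}
Let $U'$ be collapsed and let $\eps>0$. In any neighborhood of $\overline{U'}$ there are Jordan domains $G\subset G'$ containing $\overline{U'}$ so that $\diam_{h_j(G')}h_j(G)\le\eps W_j$ for all large~$j$.
\end{proposition}

\begin{proof}
Let $U$ be a periodic component in the orbit of $U'$, and let $x$ be the class~$\partial U$. Choose a Jordan domain $O\supset\overline U$ so that $\overline O$ meets no other component of $\mathcal P$ and $O\cap J\subset\Sigma(x,\eps_0)$. Set $V_j=h_j(O)$.

No iterate of $f$ has a critical value in $\overline O\setminus U$. So if $f^n(U'')=U$, the component $O_n(U'')$ of $f^{-n}(O)$ containing $U''$ is a Jordan domain, and $O_n(U'')\setminus\overline{U''}$ covers the annulus $O\setminus\overline U$. By hyperbolicity, the lifts of the radial arcs of this annulus shrink uniformly. Hence $O_n(U'')$ shrinks to $\overline{U''}$ as $n\to\infty$. By \eqref{eq:conj}, $f_j^n$ maps $h_j(O_n(U''))$ properly onto $V_j$, with degree independent of~$j$.

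Take the union of $\CCa\setminus O$ and the Fatou components that meet it. Since $U$ is isolated, the closure of this set is disjoint from $\overline U$, and so it misses $\Sigma(x,5\eta)$ for some $\eta>0$. For a small enough neighborhood $O^*$ of $\overline U$, the set $O^*\cap J$ and the boundaries of the Fatou components meeting $O^*$ lie in $\Sigma(x,\eta)$. Then every path from $h_j(O^*)$ to $\partial V_j$ is in $\Gamma_j(4\eta)$, so $(h_j(O^*),V_j)$ is a window.

Measure radii in $V_j$ from the attracting periodic point $a\in h_j(U)$. Since $h_j(U)$ is a union of two half-planes, its radius $r_j$ is $o(W_j)$ by Proposition~\ref{prop:small}. Let $N\ge N(\eta)$ be a multiple of the period so large that $\overline{O_{mN}(U)}\subset O^*$ for all $m\ge1$. Let $R_j(m)$ be the radius of $h_j(O_{mN}(U))$. All critical values of $f_j^N$ in $V_j$ lie in $h_j(U)$, so Proposition~\ref{prop:loosen}, with $w=a$, gives
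\[
R_j(m+1)\le(1-s)R_j(m)+C(s^2W_j+r_j+1),
\]
with $C$ independent of~$m$. Put $R(m)=\limsup_jR_j(m)/W_j$. Taking $s=1$ shows that $R(2)$ is finite. Then $\limsup_mR(m)\le Cs$ for each $s\in(0,1]$, so $R(m)\to0$.

Finally, fix $n$ so that $f^n(U')=U$ and $G'=O_n(U')$ lies in the given neighborhood. Let $G=O_{n+mN}(U')$. A proper map of degree $D$ between disks is a Blaschke product in suitable coordinates. From the product formula, the preimage of a disk of radius $R$ lies within distance $R+\log D$ of the $D$ preimages of its center. Since $h_j(G)$ is connected, its diameter in $h_j(G')$ is at most $2D(R_j(m)+\log D)$. Take $m$ large.
\end{proof}

\section{Bounds and compactness}\label{sec:proof}

\subsection{Covering the Julia set}

In this section distances and balls $D(y,r)$ are spherical unless stated otherwise.

\begin{lemma}\label{lem:balls}
There are $\Lambda>1$ and $\eta>0$ with the following property. If $y\in J$ is not on the boundary of a collapsed component, then for some arbitrarily small $r$ there is an $n$ so that
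\begin{itemize}
\item $f^n$ is injective on $\overline{D}(y,\Lambda r)$, and
\item for every continuum $X\subset J$ meeting $\overline D(y,r)$ and $\partial D(y,\Lambda r)$, the $\sigma$-diameter of $f^n(X)$ is greater than~$\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
By hyperbolicity and the Koebe distortion theorem, there is a $\kappa>0$ with the following property. For each $\kappa'<\kappa/2$ there is a $\Lambda$ so that, for all $y\in J$ and all $n$, there is an $r$ for which $f^n$ is injective on $\overline D(y,\Lambda r)$, maps $\overline D(y,r)$ into $D(f^n(y),\kappa')$, and maps $\partial D(y,\Lambda r)$ outside $D(f^n(y),\kappa)$. Here $r\to0$ as $n\to\infty$.

Let $Z$ be the union of the finitely many boundaries of collapsed components with diameter at least~$\kappa/2$. Choose $m$ so that the local inverses of $f^m$ near $J$ contract by a factor of~$2$. The set $f^{-m}(Z)$ is a finite union of boundaries of collapsed components, and those not in $Z$ are at positive distance from~$Z$. So, for $\kappa'$ small, if $y$ and $f^m(y)$ are both within $2\kappa'$ of $Z$, then $\dist(y,Z)\le\dist(f^m(y),Z)/2$. Hence an orbit that never meets $Z$ is infinitely often at distance at least $2\kappa'$ from it.

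At such a time $n$, the continuum $f^n(X)$ has diameter at least $\kappa/2$ and contains a point at distance at least $\kappa'$ from~$Z$. The continua in $J$ with these two properties form a compact family, and by (B3) none of them lies in a single class. So their $\sigma$-diameters are bounded below.
\end{proof}

\subsection{The a priori bound}

\begin{proposition}\label{prop:bound}
For every $\eta>0$, the family $\Gamma_j(\eta)$ is narrow.
\end{proposition}

\begin{proof}
By \eqref{eq:compare} it is enough to bound $W_j$, so suppose that $W_j\to\infty$ along a subsequence. Scale $\sigma$ so that $\eps_0=10$.

Write $J$ as a finite union of continua of $\sigma$-diameter at most~$1$. After passing to a subsequence, there are two of them, $X$ and $X'$, with $\sigma(X,X')\ge8$, so that the paths from $h_j(X)$ to $h_j(X')$ have modulus $M_j\ge cW_j$, where $c>0$. The annulus $\mathcal A_j$ between these continua is conformally $(\RR/M_j\ZZ)\times(0,1)$. Its vertical segments have modulus~$M_j$. A connected subset of $\mathcal A_j$ with hyperbolic diameter $L$ meets a family of verticals of modulus at most~$L$. Let
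\[
K\coloneqq\{\,y\in J\mid\sigma(y,X\cup X')\ge1\,\}.
\]

Suppose a vertical lands at both ends and has no $1$-jump. Follow its points in $J_j$, starting from $h_j(X)$. Stop at the first one with $\sigma$-distance at least $5$ from $X$, and go back to the last one before it with $\sigma$-distance at most~$3$. Call the subpath between them the \emph{middle} of the vertical. All of its points in $J_j$ have $\sigma$-distance between $2$ and $6$ from $X$, so they lie in~$h_j(K)$. Its endpoints are at $\sigma$-distance at least $2$, so their images under $h_j^{-1}$ are at spherical distance at least some constant $\ell>0$.

We next choose a cover of~$K$. Take $\Lambda$ and $\eta$ from Lemma~\ref{lem:balls}, and let $\eps>0$. By the $5r$-covering lemma, the points of $J$ that are not on collapsed components are covered by countably many balls $D(y_i,r_i)$ as in Lemma~\ref{lem:balls}, with times $n_i$, so that the balls $D(y_i,r_i/5)$ are disjoint. Since $J$ has zero area, by using small radii we can arrange that
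\[
\sum_ir_i^2\le\eps,\qquad 2\Lambda r_i\le\ell/2.
\]
Enumerate the collapsed components with boundary in~$K$. By Proposition~\ref{prop:collapsed} and the Schwarz lemma, the closure of the $k$th one has a neighborhood $G_k$ so that the verticals meeting $h_j(G_k)$ have modulus at most $2^{-k-2}M_j$ for large~$j$. Pass to a finite subcover of $K$ by the balls and the~$G_k$.

Let $\mathcal N$ be a finite union of Fatou components, containing all those with diameter above some small threshold. We take it large enough to have three properties.
\begin{enumerate}
\item[(i)] Every Fatou component outside $\mathcal N$ whose boundary meets $K$ lies in the union of the finite cover.
\item[(ii)] $\mathcal N$ contains $f^{-n_i}(\mathcal P)$ for each~$i$.
\item[(iii)] If a path avoids $\mathcal N$ and joins $D(y_i,r_i)$ to $\partial D(y_i,\Lambda r_i)$, then its image under $f^{n_i}$ meets $J$ in a set of $\sigma$-diameter at least~$\eta$.
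\end{enumerate}
To obtain (iii), let the threshold tend to zero. The intersections of such paths with $J$ then subconverge to continua as in Lemma~\ref{lem:balls}.

For each component $U$ of $\mathcal N$, cover the prime ends landing in $K$ by finitely many intervals $I$ from Lemma~\ref{lem:windows}, with $Y=X\cup X'$. Each of the resulting domains $V_j$ is contained in $\mathcal A_j$ or disjoint from it. By Proposition~\ref{prop:small} and the Schwarz lemma, the verticals meeting $\overline{P_j(I)}$ have modulus $o(W_j)$. Hence so do the verticals meeting $h_j(K\cap\partial U)$.

Discard these verticals, those meeting some $h_j(G_k)$, and those that fail to land or have a $1$-jump. For large $j$, the rest have modulus at least~$M_j/2$. Let $h_j(\gamma)$ be the middle of one of them. Then $\gamma$ avoids $\mathcal N$, since it could only enter a component $U$ through $K\cap\partial U$. By (i), it is covered by the balls $D(y_i,r_i)$.

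Let $\rho$ be admissible for $\Gamma_j(\eta)$, with area at most $2C(\eta)W_j$. By (ii) and \eqref{eq:conj}, $f_j^{n_i}$ is injective on $h_j\bigl(\overline D(y_i,\Lambda r_i)\setminus\mathcal N\bigr)$. Let $\rho_i$ be the pull-back of $\rho$ to this set, extended by zero. The metric $\rho^*=\max_ir_i\rho_i$ has area at most $2\eps C(\eta)W_j$.

Traverse $\gamma$ in steps: pick a ball $D(y_i,r_i)$ containing the current point, and continue until $\partial D(y_i,\Lambda r_i)$. A step moves a distance at most $2\Lambda r_i$, and only the last step can be incomplete. By (iii), the image under $h_j$ of a complete step has $\rho^*$-length at least~$r_i$. So $h_j(\gamma)$ has $\rho^*$-length at least $\ell/(4\Lambda)$, and
\[
cW_j/2\le M_j/2\le(4\Lambda/\ell)^2\cdot2\eps C(\eta)W_j.
\]
The constants $c$, $\ell$, $\Lambda$, and $\eta$ were fixed before $\eps$, so this is a contradiction.
\end{proof}

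\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mu$ be the measure of maximal entropy of~$f$. It is non-atomic and mixing, its support is $J$, and $\mu(f(X))\le d\,\mu(X)$ for every closed set $X$ \cite{Lyu83}. Every class has measure zero. Otherwise, by invariance of $\mu$, some periodic class would have positive measure. By mixing it would have full measure, and so it would be all of~$J$.

Conjugate each $f_j$ so that $\mu_j=(h_j)_*\mu$, viewed on the unit sphere in $\RR^3$, has center of mass at the origin \cite{DE86}. Then the atoms of any weak limit $\mu_\infty$ have mass at most~$1/2$. We claim that the $f_j$ lie in a compact subset of $\Rat_d$.

If not, pass to a subsequence so that $\mu_j\to\mu_\infty$ and the pairs of homogeneous polynomials defining $f_j$ converge projectively to a pair with a common zero~$p$. By Hurwitz's theorem there is a point $p'$ so that, for each closed disk $D$ around $p$, the image $f_j(D)$ eventually contains any given compact subset of $\CCa\setminus\{p'\}$. Hence $\mu_\infty(D)\ge1/(2d)$, and
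\[
1/(2d)\le\mu_\infty(\{p\})\le1/2.
\]
So there is an $r_0>0$ such that, for each $r<r_0$ and all large $j$, both complementary components of the annulus $D(p,r_0)\setminus\overline D(p,r)$ have $\mu_j$-measure greater than $1/(3d)$.

For each $x\in Q$, apply Lemma~\ref{lem:barrier} to a compact set of measure greater than $1-1/(3d)$. Call the results $\eta_x$ and~$A_j^x$. Finitely many of the sets $\Sigma(x,\eta_x)$ cover~$J$. The continua $J_j$ and $A_j^x$ meet both sides of the annulus, so they meet every concentric circle in it. Each such circle therefore joins $h_j(\Sigma(x,\eta_x))$ to $A_j^x$ for one of the finitely many~$x$. By Lemma~\ref{lem:barrier} and Proposition~\ref{prop:bound}, the modulus of these circles is bounded independently of $r$ and~$j$. But it tends to infinity as $r\to0$. This proves boundedness.

Now suppose that $f_j\to g$ in $\Rat_d$, after conjugating and passing to a subsequence. We may assume that the sets $\{\,(h_j(y),q(y))\mid y\in J\,\}$ converge to a compact set $\mathcal G\subset\CCa\times Q$. It is forward-invariant under $g\times F$. Its projection to $\CCa$ contains $J(g)$, because repelling cycles persist.

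We check that $\mathcal G$ is a graph. Suppose $h_j(y_j)$ and $h_j(y_j')$ have the same limit, while $y_j\to y$ and $y_j'\to y'$ with $y\not\sim y'$. Take continua $X$ and $X'$ that are neighborhoods of $y$ and $y'$ in $J$, with $\sigma(X,X')>0$. Some iterate $f^n$ maps both onto~$J$. Since $f_j^n\to g^n$, the diameters of $h_j(X)$ and $h_j(X')$ are bounded below. Their distance tends to zero, so the modulus of the paths joining them tends to infinity, contrary to Proposition~\ref{prop:bound}.

So $\mathcal G$ defines a continuous map $\chi$ on $J(g)$ with $\chi\circ g=F\circ\chi$. To see that it is onto, take any $X$ as above, and points $z_j\in J_j$ converging to a point of~$J(g)$. Their preimages under $f_j^n$ in $h_j(X)$ accumulate at a point of $J(g)$ that $\chi$ sends into~$q(X)$. Thus the compact set $\chi(J(g))$ is dense in~$Q$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:carpet}]
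Every Fatou component is isolated. Let $\sim$ collapse the boundary of each one to a point. This relation is closed and invariant, identifies the ends of every leaf of every sequence, and satisfies (B1) and (B3). The proof of Lemma~\ref{lem:balls} used only (B3) and the fact that preimages of collapsed components are collapsed, so it applies here. A continuum in $Q$ is uncountable, so it contains a class that is a single point~$y$. Its preimage in $J$ is a continuum through $y$, because the classes are connected. Lemma~\ref{lem:balls} now gives (B2), and Theorem~\ref{thm:main} applies to every sequence.
\end{proof}

\section{Matings of Blaschke products}\label{sec:matings}

\subsection{A test for expansion}

The following holds for any hyperbolic $f$ with connected Julia set.

\begin{proposition}\label{prop:test}
Let $\sim$ be a forward-invariant equivalence relation on $J$ whose classes are finite, with only finitely many of them exceeding any given diameter. Suppose that the closure of the forward orbit of each class with more than one point contains a periodic point. Then $\sim$ is closed and satisfies \textup{(B2)} and \textup{(B3)}.
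\end{proposition}

\begin{proof}
Closedness and (B3) are immediate. Use a metric on $J$ in which $f$ multiplies all distances up to some $\kappa>0$ by at least $\lambda>1$. Call a class \emph{large} if its diameter exceeds~$\kappa$. Every class with more than one point eventually maps into a large class. For each of the finitely many large classes choose a cycle in its orbit closure, and let $Z\subset J$ be the union of the classes meeting these cycles. Then $Z$ is finite and forward-invariant. So it has a neighborhood $O$ on which $f$ multiplies the distance to $Z$ by at least~$\lambda$. Choose $\eps$ so that $O$ contains all points within $\sigma$-distance $2\eps$ of $Z$, and so that every continuum in $J$ of diameter at least $\kappa$ has $\sigma$-diameter greater than~$\eps$.

Suppose $X\subset Q$ is a continuum and every $X_n=F^n(X)$ has diameter at most~$\eps$. Each $X_n$ is a continuum, since $F$ is finite-to-one. It must contain a class with more than one point, for otherwise $q^{-1}(X_n)$ would be a continuum in $J$ and would grow to diameter~$\kappa$. So some large class $x$ lies in infinitely many~$X_n$.

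If the orbit of $x$ lands in $Z$, then for large $n$ the orbit of $q^{-1}(X_n)$ stays in~$O$. This forces $q^{-1}(X_n)\subset Z$, which is impossible. So the orbit of a point $y\in x$ accumulates on $Z$ without meeting it. There are arbitrarily large $p$ so that $x$ and $F^p(x)$ lie in a common $X_m$, and then
\[
\sigma(f^n(y),f^{n+p}(y))\le\eps\quad\text{for all }n\ge0.
\]
The orbit of $y$ makes arbitrarily long, but finite, visits to~$O$. Choose $n$ so that $f^n(y),\dots,\allowbreak f^{n+p-1}(y)$ lie in $O$ and $f^{n+p}(y)$ does not. Then $f^n(y)$ is within $\lambda^{-p}\diam J$ of $Z$, and so within $\sigma$-distance $\eps$ of $Z$ if $p$ is large. This puts $f^{n+p}(y)$ in $O$, a contradiction.
\end{proof}

\subsection{The leaves of a generic degeneration}

Now let $f(z)=z^d$, and identify $J$ with $\RR/\ZZ$, so that $f(t)=dt$. Suppose $B_j\to(B,H)$ with $(B,H)$ generic. Let $\psi_j\colon\RR/\ZZ\to\partial\DD$ be the orientation-preserving conjugacy from $f$ to $B_j$ with $\psi_j(0)=1$. If $B_j$ is one side of a mating, then $w_j$ on that side is computed from the intervals $\psi_j(I)$ in the unit circle. If $H$ is empty, the $\psi_j$ converge to a homeomorphism and there are no leaves. Otherwise, for $\zeta\in H$, set
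\[
I_\zeta\coloneqq[\theta(\zeta),\theta(\zeta)+1/d],\qquad v_\zeta\coloneqq f(\theta(\zeta)).
\]

\begin{lemma}\label{lem:leaves}
Every leaf on this side joins the two endpoints of a component of $f^{-n}(I_\zeta)$, for some $n\ge0$ and $\zeta\in H$. The forward orbits of the points $v_\zeta$ are infinite and pairwise disjoint, and each accumulates on a periodic point.
\end{lemma}

\begin{proof}
Since $1\notin H$, we have $B_j\to B$ locally uniformly away from~$H$. The push-forward of Lebesgue measure by $\psi_j$ is the measure of maximal entropy of~$B_j$. As $B$ is not constant, DeMarco's theorem \cite[Theorem~0.1]{DeM05} says that these measures converge weakly to
\[
\nu=\sum_{n\ge0}d^{-n-1}\sum_{z\in B^{-n}(H)}\delta_z.
\]
The support of $\nu$ is the whole circle, and it has no atom at~$1$. So the monotone maps $\psi_j$ converge uniformly to a continuous monotone map $\psi$, whose fiber over $z$ is an arc of length $\nu(\{z\})$. By genericity this length is $d^{-n-1}$ if $B^n(z)\in H$, and is zero if there is no such~$n$. By \eqref{eq:angle}, the fiber over a hole $\zeta$ is~$I_\zeta$.

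We have $\psi(f(t))=B(\psi(t))$ whenever $\psi(t)\notin H$. Letting $t$ approach $I_\zeta$ from outside gives $\psi(v_\zeta)=B(\zeta)$, and then $\psi(f^k(v_\zeta))=B^{k+1}(\zeta)$ for all~$k$. The fibers over these points, and over periodic points of $B$, are single points. This proves the second statement.

Let $\{s,t\}$ be a leaf. Then $\psi(s)=\psi(t)$, since otherwise small intervals around $s$ and $t$ would have images that stay apart. Let $\alpha$ be the arc from $s$ to $t$ within the fiber. Suppose $\alpha$ is not one of the~$I_\zeta$. Then its length is less than $1/d$, so $f$ is injective on it, and by \eqref{eq:push} the endpoints of $f(\alpha)$ form a leaf.

We claim that $f(\alpha)$ again lies in a fiber. This is clear unless $\alpha\subset I_\zeta$ for some~$\zeta$. In that case the fiber containing the new leaf contains one of the two closed arcs between its endpoints. That fiber does not contain $v_\zeta$, and $v_\zeta$ is not in the interior of~$f(\alpha)$. So the arc it contains is $f(\alpha)$, as claimed.

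We can repeat this step, and the length is multiplied by $d$ each time. Hence some iterate maps $\alpha$ injectively onto an arc~$I_\zeta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:double}}

If there are no holes there is nothing to prove, so we may assume $d\ge3$. For $\zeta\in H^\pm$ and each component of $f^{-n}(I_\zeta)$, draw the geodesic joining its endpoints, inside the circle for $H^+$ and outside it for~$H^-$. Call it an \emph{edge} of sign $\pm$ and type $(n,\zeta)$. It spans an arc of length $d^{-n-1}$, and $f^{n+1}$ sends both endpoints to~$v_\zeta$. Let $\sim$ be the relation generated by the edges. It is forward-invariant, and by Lemma~\ref{lem:leaves} it identifies the ends of every leaf.

Any two equivalent points have the same image under some iterate. Since the orbits of the $v_\zeta$ of one sign are infinite and disjoint, all edges of one sign in a class have the same type. In particular they span disjoint arcs. So a class with edges of only one sign has just one edge. Consider a class with edges of both signs, of types $(n^+,\zeta^+)$ and $(n^-,\zeta^-)$, where by symmetry $n^+\le n^-$. The endpoints of the positive edges lie in one coset of $d^{-n^+-1}\ZZ/\ZZ$.
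\begin{itemize}
\item If $n^+<n^-$, a negative edge is too short to join two points of this coset. So the class has one positive edge and at most two negative ones, forming an arc.
\item If $n^+=n^-$, the whole class lies in this coset, which cuts the circle into equal arcs. The edges of each of the two types span every $d$th arc. They span different arcs, since $\theta(\zeta^+)\ne\theta(\zeta^-)$. As $d\ge3$, the class has two edges, again forming an arc.
\end{itemize}
Thus each $\widehat x$ is contained in an arc, which gives (B1). The classes have at most four points, and only finitely many exceed any given diameter. By Lemma~\ref{lem:leaves} and Proposition~\ref{prop:test}, the relation binds the sequence of matings. Theorem~\ref{thm:main} shows that the sequence is bounded.

It remains to see that the hypotheses hold almost everywhere. Lebesgue measure on the circle is invariant and ergodic for a Blaschke product $B$ of degree $e\ge2$ fixing~$0$. So almost every orbit is dense. Grand orbits are countable, so $(B,H)$ is generic for almost every~$H$.

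Conjugate $B$ on the circle to $x\mapsto ex$ on $\RR/\ZZ$, with $1$ corresponding to $0$, and let $x_1,\dots,x_{d-e}\in(0,1)$ correspond to the holes. Then \eqref{eq:angle} becomes
\[
\theta(\zeta_k)=\sum_{n\ge0}d^{-n-1}\sum_i\lceil e^nx_k-x_i\rceil.
\]
With the other holes fixed, this is a strictly increasing function of~$x_k$. By Fubini's theorem, for each $H^+$, almost every $H^-$ has no angle in common with it.\qed

\end{document}
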